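\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\title[Sharp bounds for nodal domains]{Sharp bounds for the local volume and the inner radius of nodal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nodal domains, inner radius, covering lemmas, propagation of smallness}

\begin{document}
\begin{abstract}
Let $u$ be a Laplace eigenfunction with eigenvalue $\lambda$ on a closed smooth manifold of dimension $n\ge3$. We prove that a nodal component of $u$ in a ball of radius $r$ which meets the concentric half ball has volume at least
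\[
c\min\bigl\{\lambda^{-n/2},\,r^n(\sqrt\lambda\log\lambda)^{1-n}\bigr\},
\]
and that spherical harmonics attain this order, logarithm included, at every scale. This settles the local Courant problem of Donnelly and Fefferman, for which the Chanillo--Muckenhoupt covering lemma was devised. We also determine the smallest possible order of the inner radius of a nodal domain. It is $\lambda^{-1/2}(\log\log\lambda)^{-1/2}$ for $n=3$ and $\lambda^{-1/2}(\log\lambda)^{-(n-3)/2}$ for $n\ge4$, and it is attained on the round sphere and on the flat torus.
\end{abstract}
\maketitle

\section{Introduction}

In what follows $M$ is a closed connected smooth Riemannian manifold of dimension $n\ge3$, and $u\not\equiv0$ is a real solution of $\Delta u+\lambda u=0$ on $M$ with $\lambda\ge\lambda_0$. Balls are open geodesic balls, $aB$ is the concentric dilate of $B$, and $|E|$ is the volume of $E$. The positive constants $c$, $C$, $r_0$ and $\lambda_0$ depend only on $M$.

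Donnelly and Fefferman \cite{DF90} proved a local form of Courant's theorem: if a component $\Omega$ of $B\cap\{u\ne0\}$ meets $\frac12B$, then $|\Omega|\ge c\lambda^{-k}|B|$ for some $k=k(n)$. To lower $k$, Chanillo and Muckenhoupt \cite{CM} introduced a covering lemma in which the selected balls are dilated by only $1+\delta$. Lu \cite{Lu} and Han and Lu \cite{HL} lowered $k$ further by reducing the multiplicity in that lemma, and Mukherjee \cite{Mu} has now found the optimal multiplicity $\delta^{-(n-1)/2}$. The exponents $k$ in \cite{CM,Lu,HL} are quadratic in $n$. Mangoubi \cite{Ma10} obtained an exponent linear in $n$ for real-analytic metrics, and a nearly sharp bound on surfaces. Our first theorem solves the problem which motivated these covering lemmas.

\begin{maintheorem}\label{thm:volume}
Let $B$ be a ball of radius $r\le r_0$, and let $\Omega$ be a component of $B\cap\{u\ne0\}$ which meets $\frac12B$. Then
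\begin{equation}\label{eq:volume}
|\Omega|\ge c\min\bigl\{\lambda^{-n/2},\,r^n(\sqrt\lambda\log\lambda)^{1-n}\bigr\}.
\end{equation}
On the round sphere $S^n$, for every eigenvalue $\lambda\ge\lambda_0$ and every $0<r\le r_0$, there are $u$, $B$ and $\Omega$ for which the reverse inequality holds with $C$ in place of $c$.
\end{maintheorem}

In particular, the optimal exponent is $k=n/2$. To prove \eqref{eq:volume} we compare, as in \cite{Ma10}, the rapid growth of $u$ along a narrow domain with an upper bound for that growth. Here the upper bound is the Remez inequality of Logunov and Malinnikova \cite{LM}.

The harder point is that the logarithm is necessary. We construct spherical harmonics of degree $\ell$ with a nodal tube of length $r$ and width $O(r/(\ell\log\ell))$. They grow steadily along the tube, by a total factor $\ell^{c\ell}$. A polynomial of degree $\ell$ cannot grow in this way along a line. Our tube instead follows an exponential curve which approaches a line of zeros of order comparable to $\ell$.

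A nodal domain is a component of $\{u\ne0\}$, and its inner radius is the radius of the largest ball it contains. The inner radius is at most $C\lambda^{-1/2}$, and on surfaces it is comparable to $\lambda^{-1/2}$ \cite{Ma08a}. In higher dimensions, Lieb \cite{Li} showed that a domain with first eigenvalue $\lambda$ contains most of a ball of radius $c\lambda^{-1/2}$. Georgiev and Mukherjee \cite{GM} showed that this ball can be centered at a maximum point of $|u|$. After the power bounds of Mangoubi \cite{Ma08b}, Charron and Mangoubi \cite{ChM} proved that the inner radius is at least $c\lambda^{-1/2}(\log\lambda)^{-(n-2)/2}$. The second theorem gives the exact loss. For $t>1$, put
\[
\omega(t)=(\log t)^{-1/2}\quad(n=3),\qquad \omega(t)=t^{-(n-3)/2}\quad(n\ge4).
\]

\begin{maintheorem}\label{thm:inradius}
Every nodal domain $\Omega$ contains the ball of radius
\begin{equation}\label{eq:inradius}
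c\lambda^{-1/2}\omega(\log\lambda)
\end{equation}
about any point where $|u|$ attains its maximum over $\Omega$. On $S^n$, every eigenvalue $\lambda\ge\lambda_0$ has an eigenfunction with a nodal domain of inner radius at most $C\lambda^{-1/2}\omega(\log\lambda)$. The same holds on $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$ for infinitely many eigenvalues.
\end{maintheorem}

The lower bound refines the argument of \cite{ChM}. We measure the complement of $\Omega$ by its capacity along a chain of balls, which is built in the manner of Domar \cite{Do}. We recall, but have not been able to confirm, an announcement by Charron of a lower bound of this form, and we claim no priority for that half of the theorem. In both theorems the main contribution is the matching example.

The example in Theorem~\ref{thm:inradius} starts from Hayman's observation \cite{Ha} that thin spikes hardly change the first eigenvalue. Runge approximation was used to prescribe level sets by Enciso and Peralta-Salas \cite{EP}, and was quantified through duality and three-ball inequalities by R\"uland and Salo \cite{RS}. Nazarov, Polterovich and Sodin \cite{NPS} transplanted functions of double exponential growth to $S^2$. We arrange the spikes in a hierarchy of grids, so that each point of a spike is joined to the exterior by only $O(\log\lambda)$ balls. This is what yields the exact order.

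Theorem~\ref{thm:volume} is proved in Section~\ref{sec:volume}, and Theorem~\ref{thm:inradius} in Section~\ref{sec:inradius}.

\section{The volume of a local nodal domain}\label{sec:volume}

\subsection{Propagation of smallness}

We quote two results of Logunov and Malinnikova \cite[Theorem~2.1 and Section~4]{LM}. First, there is $\gamma=\gamma(M)\in(0,1)$ with the following property. If $B$ has radius at most $\lambda^{-1/2}$, if $\Delta f+\lambda f=0$ in $2B$, and if $E\subset B$ satisfies $|E|\ge4^{-n}|B|$, then
\begin{equation}\label{eq:smallness}
\sup_B|f|\le C\Bigl(\sup_E|f|\Bigr)^{\gamma}\Bigl(\sup_{2B}|f|\Bigr)^{1-\gamma}.
\end{equation}
Second, if $B$ has radius at most $r_0$ and $E\subset B$ has positive measure, then
\begin{equation}\label{eq:remez}
\sup_B|u|\le\bigl(C|B|/|E|\bigr)^{C\sqrt\lambda}\sup_E|u|.
\end{equation}
These are the results of \cite{LM} for the harmonic functions $f(x)e^{\sqrt\lambda t}$ and $u(x)e^{\sqrt\lambda t}$. The doubling index of the latter is at most $C\sqrt\lambda$ at every scale by \cite{DF88}.

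\subsection{Selection of balls from a chain}

Let $E\subset M$ be measurable, $\eta>0$ and $0<R\le r_0$. An \emph{$(E,\eta,R)$-chain of length $K$} consists of points $x_0,\dots,x_K$ and radii $r_0',\dots,r_{K-1}'\in(0,R]$ such that, for $0\le j<K$,
\[
d(x_0,x_j)<R\le d(x_0,x_K),\qquad d(x_j,x_{j+1})\le2r_j',\qquad |E\cap B_j|\ge\eta (r_j')^n,
\]
where $B_j=B(x_j,r_j')$. Let $I_j\subset\mathbb R$ be the closed interval with center $d(x_0,x_j)$ and length $4r_j'$.

\begin{lemma}\label{lem:chain}
For every such chain there is a set $\mathcal J$ of indices such that the intervals $I_j$, $j\in\mathcal J$, are pairwise disjoint and
\begin{equation}\label{eq:selection}
r_j'\ge\frac R{8K}\quad(j\in\mathcal J),\qquad \sum_{j\in\mathcal J}r_j'\ge\frac R{24}.
\end{equation}
Consequently $|E|\ge\eta(R/24)^nK^{1-n}$.
\end{lemma}

\begin{proof}
Since $I_j$ contains $d(x_0,x_j)$ and $d(x_0,x_{j+1})$, the intervals cover $[0,R]$. Those with $r_j'<R/(8K)$ have total length at most $R/2$. By Vitali's lemma, the others contain a disjoint subfamily of total length at least $R/6$. This proves \eqref{eq:selection}. The function $d(x_0,\cdot)$ maps $B_j$ into $I_j$, so the selected balls are disjoint. Hence $|E|\ge\eta\sum_{j\in\mathcal J}(r_j')^n$, and H\"older's inequality gives the last assertion.
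\end{proof}

\subsection{Proof of Theorem~\ref{thm:volume}}

\begin{proof}
The function $v=|u|\mathbf 1_\Omega$ is locally Lipschitz in $B$ and satisfies $\Delta v\ge-\lambda v$ weakly. By the $L^2$ local bound for subsolutions \cite[Theorem~8.17]{GT}, there is a small $\eta=\eta(M)>0$ such that
\begin{equation}\label{eq:growth}
\sup_{B(x,t)}v\ge2v(x)\quad\text{if}\quad B(x,t)\subset B,\quad t\le\lambda^{-1/2},\quad|\Omega\cap B(x,t)|\le\eta t^n.
\end{equation}
We may assume that $|\Omega|\le\eta\lambda^{-n/2}$. For $1/2\le s\le1$, put $V(s)=r^{-n}|\Omega\cap sB|>0$ and $X(s)=\log(C/V(s))$, with $C$ so large that $X\ge1$. We claim that
\begin{equation}\label{eq:recursion}
V(s+h)\ge ch^n\bigl(\sqrt\lambda\,X(s)\bigr)^{1-n}\qquad(1/2\le s<s+h\le1).
\end{equation}

Let $E=\Omega\cap(s+h)B$. The claim is immediate if $|E|>\eta(hr/4)^n$, so assume the opposite. Let $x_0$ maximize $v$ over $\overline{sB}$. Suppose that $v(x_j)>0$ and $d(x_0,x_j)<hr/2$. Then $x_j$ is an interior point of $E$, and by continuity there is
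\[
0<r_j'\le(|E|/\eta)^{1/n}\le\min\{\lambda^{-1/2},hr/4\}
\]
with $|E\cap B_j|=\eta(r_j')^n$. Since $\overline{B_j}\subset(s+h)B$, \eqref{eq:growth} provides $x_{j+1}\in\overline{B_j}$ with $v(x_{j+1})\ge2v(x_j)$. As $v$ is bounded, the construction ends with an $(E,\eta,hr/2)$-chain of some length $K$. Applying \eqref{eq:remez} to $\Omega\cap sB$ gives
\[
2^Kv(x_0)\le\sup_B|u|\le e^{C\sqrt\lambda X(s)}v(x_0).
\]
Thus $K\le C\sqrt\lambda X(s)$, and Lemma~\ref{lem:chain} proves \eqref{eq:recursion}.

Taking logarithms and using $(n-1)\log X\le X/2+C$, we obtain
\[
X(s+h)\le C\log\lambda+n\log(1/h)+\tfrac12X(s).
\]
Iterate this inequality along $s_j=\frac12+2^{-j-1}$, $j\ge1$. Since $X(s_j)\le X(1/2)<\infty$, it follows that $X(3/4)\le C\log\lambda$. Now \eqref{eq:recursion} with $s=3/4$ and $h=1/4$ gives \eqref{eq:volume}.

On $S^n$, the polar nodal domain of a zonal harmonic has volume at most $C\lambda^{-n/2}$. The second term in \eqref{eq:volume} is attained by Proposition~\ref{prop:tube} below.
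\end{proof}

\subsection{A thin nodal tube}

The mean of $\cos(\theta\cdot\xi)$ over $\theta\in S^{n-2}$ is a positive multiple of a Bessel function of $|\xi|$, and is negative for some value $|\xi|=A$. Passing to a Riemann sum, we fix finitely many $\theta^{(k)}\in S^{n-2}$ and $c_k>0$ such that
\begin{equation}\label{eq:profile}
\sum_kc_k=1,\qquad\sum_kc_k\cos(\theta^{(k)}\cdot\xi)\le-c\quad(|\xi|=A).
\end{equation}
For a large integer $\ell$, set
\[
N=\lfloor\ell/3\rfloor,\quad L=10^{-3}\log N,\quad\Lambda=NL,\quad m=\lceil N^{0.99}\rceil,\quad\rho(s)=N^{-3/5}e^{Ls},\quad\rho_+=N^{-0.59}.
\]
Then, as $\ell\to\infty$,
\begin{equation}\label{eq:parameters}
\begin{gathered}
N^{-0.61}\le|\rho(s)|\le\rho_+\qquad(s\in\mathbb C,\ |s|\le10),\\
\Lambda L\rho_+^2=o(1),\qquad\Lambda\rho_+=o(m),\qquad\ell=o(\Lambda).
\end{gathered}
\end{equation}
In coordinates $(x,s,y)\in\mathbb R^{n-1}\times\mathbb R\times\mathbb R$, define
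\[
\mathcal T=\{(x,s,1):|s|\le1,\ |x-\rho(s)e_1|\le A/\Lambda\},\qquad D=\partial_s^2+\kappa^2\partial_y^2.
\]
Here $0\le\kappa\le\kappa_0$, and $\kappa_0$ is a small dimensional constant.

\begin{lemma}\label{lem:wave}
For every $\theta\in S^{n-2}$ there is a complex homogeneous polynomial $U_\theta(x,s,y)$ of degree $\ell$ such that $(\Delta_x+D)U_\theta=0$ and
\begin{equation}\label{eq:wave}
\bigl|e^{-\Lambda s}U_\theta-e^{i\Lambda\theta\cdot(x-\rho(s)e_1)}\bigr|\le2A\kappa+o(1)\qquad\text{on }\mathcal T.
\end{equation}
The term $o(1)$ is uniform in $\theta$ and $\kappa$.
\end{lemma}

\begin{proof}
After a rotation fixing $e_1$, the vector $\theta$ lies in the span of $e_1$ and $e_2$. All our functions will be independent of the other $x$-coordinates, so we may take $x\in\mathbb R^2$. Put $\theta^\perp=(-\theta_2,\theta_1)$, $\vartheta=\theta_1+i\theta_2$, $z=x_1+ix_2$ and $\zeta=x_1-ix_2$. We treat $z,\zeta,s,y$ as independent complex variables, so that $\Delta_x=4\partial_z\partial_\zeta$. On $\mathcal T$,
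\begin{equation}\label{eq:ontube}
|z/\rho(s)-1|\le AN^{-0.39},\qquad|z|=|\zeta|\le2\rho(s).
\end{equation}

\smallskip
\noindent\textit{A local solution.} Define
\[
w=s+i\theta\cdot x=s+\tfrac i2(\bar\vartheta z+\vartheta\zeta),\qquad
W=y+i\kappa\theta^\perp\cdot x=y+\tfrac\kappa2(\bar\vartheta z-\vartheta\zeta).
\]
Every holomorphic function of $(w,W)$ is annihilated by $\Delta_x+D$. We use
\[
F=W^\ell e^{\Lambda\psi(w/W)},\qquad\psi(\sigma)=\sigma-i\tilde\theta_1(\sigma)\rho(\sigma),\qquad
\tilde\theta(\sigma)=\theta+\kappa(\ell/\Lambda-\sigma)\theta^\perp.
\]
On $\mathcal T$ we have
\[
w/W=s+i\theta\cdot x-i\kappa s\,\theta^\perp\cdot x+O(\rho_+^2),\qquad \log W=i\kappa\theta^\perp\cdot x+O(\rho_+^2).
\]
Hence
\[
F=\exp\bigl\{\Lambda s+i\Lambda\tilde\theta(s)\cdot(x-\rho(s)e_1)+O(\Lambda L\rho_+^2)\bigr\}.
\]
Since $|\tilde\theta(s)-\theta|\le2\kappa$, the function $F$ satisfies \eqref{eq:wave}. It therefore suffices to find a polynomial solution, homogeneous of degree $\ell$, which equals $F+o(e^{\Lambda s})$ on $\mathcal T$.

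For $y=1$ and complex $|s|\le3$, $|z|,|\zeta|\le8\rho_+$, we have $W=1+O(\rho_+)$ and $\psi(w/W)=s+O(\rho_+)$. By \eqref{eq:parameters}, in this region
\begin{equation}\label{eq:Fbound}
|F|\le2^m|e^{\Lambda s}|.
\end{equation}

\smallskip
\noindent\textit{An antiderivative.} On functions of $(w,W)$ we have $\partial_z=\alpha\partial$, where $\alpha=i\bar\vartheta/2$ and $\partial=\partial_w-i\kappa\partial_W$. For $|w|<4$ and $|W-1|<1/100$, put
\[
H=\alpha^{-m}\int_0^{t_*}\frac{t^{m-1}}{(m-1)!}F(w-t,W+i\kappa t)\,dt,\qquad t_*=\frac{w+6W}{1-6i\kappa}.
\]
This is Cauchy's formula for repeated integration in the direction $\partial$, starting from the line $w=-6W$. Thus $\partial_z^mH=F$, and $H$ is holomorphic and homogeneous of degree $\ell+m$.

For small $\kappa_0$ we have $\operatorname{Re}t_*\ge1$ and $|t_*|\le11$. At each point $(w',W')$ of the segment of integration, $|W'-1|\le1/100+11\kappa$ and $|w'/W'|\le10$. At such a point,
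\[
\frac{\partial\log F}{\Lambda}=-\frac{i\kappa\ell}{\Lambda W'}+\bigl(1+O(L\rho_+)\bigr)\frac{W'+i\kappa w'}{(W')^2}
\]
lies within $1/22$ of $1$. Hence $|F(w-t,W+i\kappa t)|\le e^{-\Lambda|t|/22}|F(w,W)|$ on the segment, and
\begin{equation}\label{eq:Hbound}
|H|\le(44/\Lambda)^m|F|.
\end{equation}

Let $G_0(z,s,y)$ be the restriction of $H$ to $\zeta=0$. For $j\ge0$, put
\[
T_j=\frac{(-\zeta/4)^j}{j!}\,\partial_z^{m-j}D^j,
\]
where a negative power of $\partial_z$ means repeated integration from $z=0$. Since $4\partial_z\partial_\zeta H=-DH$, the sum $\sum_{j\le m}T_jG_0$ is the Taylor polynomial of $F$ in $\zeta$ of degree $m$. By \eqref{eq:Fbound} and Cauchy's estimates on $|\zeta|\le8\rho_+$,
\begin{equation}\label{eq:error1}
\Bigl|F-\sum_{j\le m}T_jG_0\Bigr|\le2^{-m}e^{\Lambda s}\qquad\text{on }\mathcal T.
\end{equation}

\smallskip
\noindent\textit{A polynomial approximation of $G_0$.} Write $z=\rho(s)(1+t)$. The reason for the choice of $\rho$ is the identity
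\[
(N^{3/5}z)^N=(1+t)^Ne^{\Lambda s},
\]
which lets a monomial of degree $N$ supply the growth $e^{\Lambda s}$. Define $q$ by
\[
G_0(z,s,1)=(N^{3/5}z)^Nq(t,s),\qquad q(t,s)=\sum_{j\ge0}q_j(s)t^j.
\]
By \eqref{eq:Fbound} and \eqref{eq:Hbound}, $|q|\le(C/\Lambda)^m$ for $|t|\le m/N$ and $|s|\le3$. Therefore $|q_j|\le(C/\Lambda)^mN^{0.01j}$. Set
\[
p_1(z,s)=\sum_{j\le3m}q_j(s)\bigl(z/\rho(s)-1\bigr)^j.
\]
For $|z|\le4\rho_+$ and $|s|\le3$, we have $|z/\rho(s)-1|\le5N^{0.02}$, and so $|p_1|\le(C/\Lambda)^mN^{0.09m}$.

Let $p$ be the Taylor polynomial of $p_1$ in $s$ of degree $N$. On $|s|\le2$, the truncation error is at most $2(2/3)^N\le N^{-2m}$ times the preceding bound. With $t_1=N^{-0.38}$, we conclude that for $|s|\le2$,
\begin{align}
|p(z,s)|&\le(C/\Lambda)^mN^{0.09m}&&(|z|\le4\rho_+),\label{eq:pbound}\\
|p(z,s)-q(t,s)|&\le(C/\Lambda)^mN^{-1.11m}&&(|t|\le t_1).\label{eq:perror}
\end{align}
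The polynomial $(N^{3/5}z)^Np(z,s)$ has degree at most $2N+3m\le\ell+m$. Let
\[
G=(N^{3/5}z)^N\tilde p,\qquad\tilde p=y^{\ell+m-N}p(z/y,s/y),\qquad U_\theta=\sum_{j\ge0}T_jG.
\]
Then $G$ is a homogeneous polynomial of degree $\ell+m$. Each $T_jG$ is a homogeneous polynomial of degree $\ell$, and it vanishes for $j>2N$. The identity $4\partial_z\partial_\zeta T_{j+1}G=-DT_jG$ gives $(\Delta_x+D)U_\theta=0$. We now fix a point of $\mathcal T$ and compare $U_\theta$ with the sum in \eqref{eq:error1}.

\smallskip
\noindent\textit{The terms $j\le m$.} Consider the polydisc centered at $(z,s,1)$ with radius $d_1=t_1\rho(s)/10$ in the first variable and $d_2=t_1/(10L)$ in the other two. By \eqref{eq:ontube}, each of its points $(z',s',y')$ satisfies
\[
\Bigl|\frac{z'/y'}{\rho(s'/y')}-1\Bigr|\le t_1,\qquad|y'|^{\ell+m}\le C^m,\qquad|N^{3/5}z'/y'|^N\le C^me^{\Lambda s}.
\]
Homogeneity and \eqref{eq:perror} give $|G-G_0|\le(C/\Lambda)^mN^{-1.11m}e^{\Lambda s}$ on the polydisc. By Cauchy's estimates, $|T_j(G-G_0)|$ is at most this quantity times
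\[
\frac{(m-j)!\,(2j)!}{j!}\,\frac{\rho(s)^j}{d_1^{m-j}d_2^{2j}}\le\Bigl(\frac{2m}{d_1}\Bigr)^m,
\]
where we used $\rho(s)d_1\le d_2^2$. Since $m/(\Lambda d_1)\le CN^{0.98}$,
\begin{equation}\label{eq:error2}
\sum_{j\le m}|T_j(G-G_0)|\le C^mN^{-0.13m}e^{\Lambda s}.
\end{equation}

\smallskip
\noindent\textit{The terms $m<j\le2N$.} Use \eqref{eq:pbound} and Cauchy's estimates in $(s,y)$ on discs of radius $j/(10N)\le1/5$. On these discs $|y|^{\ell+m-N}\le e^j$, so for $z'\in[0,z]$,
\[
|D^j\tilde p(z',s,1)|\le(CN^2)^j(C/\Lambda)^mN^{0.09m}.
\]
Because of the factor $z^N$ in $G$, each of the $j-m$ integrations along $[0,z]$ contributes at most $|z|/N$. Also $|N^{3/5}z|^N\le C^me^{\Lambda s}$, $N\le\Lambda$, and $N|z|/j\le2N^{-0.58}$. Hence
\begin{align*}
e^{-\Lambda s}|T_jG|&\le\frac{|z|^j}{j!}\Bigl(\frac{|z|}N\Bigr)^{j-m}(CN^2)^j(C/\Lambda)^mN^{0.09m}\\
&\le\Bigl(\frac{CN|z|}j\Bigr)^jN^{0.09m}\le(CN^{-0.58})^jN^{0.09m}.
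\end{align*}
The sum over $j>m$ tends to zero. Together with \eqref{eq:error1} and \eqref{eq:error2}, this shows that $U_\theta=F+o(e^{\Lambda s})$ on $\mathcal T$.
\end{proof}

\begin{proposition}\label{prop:tube}
Let $\ell$ be large and let $B\subset S^n$ be a ball of radius $r\le r_0$. There is a real spherical harmonic $u$ of degree $\ell$ such that a component of $B\cap\{u\ne0\}$ meets $\frac12B$ and has volume at most $Cr^n(\ell\log\ell)^{1-n}$.
\end{proposition}

\begin{proof}
Take $\kappa=\tan r$ and $P=\operatorname{Re}\sum_kc_kU_{\theta^{(k)}}$. If $r_0$ is small, \eqref{eq:profile} and \eqref{eq:wave} show that $P>0$ on the central curve of $\mathcal T$ and $P<0$ on its lateral boundary. Consider the component of $\{|x|^2+s^2<1,\ P(x,s,1)\ne0\}$ containing $(\rho(0)e_1,0)$. It lies in $\mathcal T$, and so has volume at most $C\Lambda^{1-n}$.

The polynomial $P(x/\kappa,s/\kappa,y)$ is harmonic on $\mathbb R^{n+1}$ and homogeneous of degree $\ell$. Let $u$ be its restriction to $S^n$, and place the center of $B$ at $(0,0,1)$. The map $(x,s)\mapsto(\kappa x,\kappa s,1)/|(\kappa x,\kappa s,1)|$ takes the unit ball onto $B$ and has Jacobian at most $\kappa^n$. It carries the sign of $P(x,s,1)$ to the sign of $u$, and it takes $(\rho(0)e_1,0)$ into $\frac12B$.
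\end{proof}

\section{The inner radius}\label{sec:inradius}

\subsection{The capacity of a chain}

\begin{lemma}\label{lem:capacity}
Suppose that an $(E,\eta,R)$-chain of length $K$ starts at $x_0$. If $\varphi$ is Lipschitz, is supported in $B(x_0,3R)$, and equals $1$ on $E\cap B(x_0,2R)$, then
\[
\int|\nabla\varphi|^2\ge c_\eta R^{n-2}\omega(K+2)^2.
\]
\end{lemma}

\begin{proof}
Take $\mathcal J$ from Lemma~\ref{lem:chain} and put $a=R/(8K)$. Let $\mu$ be the probability measure which is uniform on each $E\cap B_j$, $j\in\mathcal J$, and gives this set a mass proportional to $r_j'$. That mass is at most $24r_j'/R$.

Suppose that a selected ball $B_j$ meets $B(y,t)$. If $r_j'\le t$, then $I_j$ lies within $4t$ of $d(x_0,y)$. Such balls have total mass at most $Ct/R$, and there are none if $t<a$. If $r_j'>t$, then $d(x_0,y)\in I_j$. This happens for at most one $j$, which contributes at most $C_\eta(r_j'/R)(t/r_j')^n$ to $\mu(B(y,t))$. Thus
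\[
\mu(B(y,t))\le C_\eta\frac tR\min\{1,(t/a)^{n-1}\}.
\]
Integrating against $t^{1-n}\,dt$, and using $\mu(M)=1$ for $t\ge R$, we obtain
\[
\int d(x,y)^{2-n}\,d\mu(x)\le\frac{C_\eta}R\Bigl(a^{3-n}+\int_a^Rt^{2-n}\,dt\Bigr)+R^{2-n}\le\frac{C_\eta R^{2-n}}{\omega(K+2)^2}.
\]
Finally, the duality between $\dot H^1$ and $\dot H^{-1}$ in normal coordinates gives
\[
1=\Bigl(\int\varphi\,d\mu\Bigr)^2\le C\int|\nabla\varphi|^2\iint d(x,y)^{2-n}\,d\mu(x)\,d\mu(y).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inradius}}

\begin{proof}
Normalize so that $u(x_*)=1=\max_\Omega|u|$, where $x_*\in\Omega$. Put $E=M\setminus\Omega$, $v=u\mathbf 1_\Omega$, and
\[
R=c_0\lambda^{-1/2}\omega(\log\lambda),\qquad B=B(x_*,R),
\]
with $c_0$ small. The function $1-v$ is nonnegative, vanishes at $x_*$, and satisfies $\Delta(1-v)\le\lambda$. The weak Harnack inequality \cite[Theorem~8.18]{GT} gives
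\begin{equation}\label{eq:harnack}
|E\cap5B|\le\int_{5B}(1-v)\le C\lambda R^{n+2}\le Cc_0^2R^n.
\end{equation}
Let $\chi$ be a standard cutoff, supported in $5B$ and equal to $1$ on $4B$. Testing $\Delta v\ge-\lambda v$ against $\chi v$ and using \eqref{eq:harnack}, we get
\begin{equation}\label{eq:energy}
\int_{4B}|\nabla v|^2\le\lambda\int\chi v^2-\frac12\int(1-v^2)\Delta\chi\le C\lambda R^n.
\end{equation}
Also, \eqref{eq:harnack} and \eqref{eq:remez}, applied to $\Omega\cap5B$, give $\sup_{5B}|u|\le e^{C\sqrt\lambda}$.

We claim that $\sup_B|u|\le A_0$ for a large constant $A_0=A_0(M)$. Suppose instead that $|u(x_0)|>A_0$ for some $x_0\in B$. If $|u(x_j)|>A_0$ and $d(x_0,x_j)<R$, then $x_j$ is an interior point of $E$. By \eqref{eq:harnack} and continuity, there is $r_j'\le R$ with $|E\cap B_j|=|B_j|/2$. Since $|u|\le1$ on $B_j\setminus E$, \eqref{eq:smallness} provides $x_{j+1}\in\overline{2B_j}$ with
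\[
|u(x_{j+1})|\ge(|u(x_j)|/C)^{1/(1-\gamma)}\ge|u(x_j)|^{1+\gamma}.
\]
All these points lie in $5B$. The construction therefore ends with an $(E,c,R)$-chain of length $K\le C\log\lambda$.

Apply Lemma~\ref{lem:capacity} to the product of $1-v$ and a cutoff which is supported in $B(x_0,3R)$ and equals $1$ on $B(x_0,2R)$. By \eqref{eq:harnack} and \eqref{eq:energy},
\[
cR^{n-2}\omega(\log\lambda)^2\le C\lambda R^n=Cc_0^2R^{n-2}\omega(\log\lambda)^2.
\]
This is false for small $c_0$, which proves the claim. The interior gradient estimate now gives $|\nabla u|\le C/R$ on $\frac12B$. Hence $u>0$ on $B(x_*,cR)$, which proves \eqref{eq:inradius}. The examples are supplied by Proposition~\ref{prop:perforated} below.
\end{proof}

\subsection{Approximation by eigenfunctions}

From now on, $M$ is $S^n$ or $\mathbb T^n$. On $S^n$, let $\lambda=\ell(\ell+n-1)$ be any large eigenvalue. For $\mathbb T^n$ we use the following consequence of the equidistribution, with a power rate, of lattice points on spheres; see \cite{DS} for $n=3$ and \cite[Chapter~11]{Iw} for $n\ge4$. There is $a=a(n)>0$ such that, for infinitely many integers $\lambda$, the set
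\[
\Xi=\{\xi/\sqrt\lambda:\xi\in\mathbb Z^n,\ |\xi|^2=\lambda\}
\]
is $\lambda^{-a}$-dense in $S^{n-1}$. On the torus we take $\lambda$ from this sequence.

Multiply all distances by $\sqrt\lambda$. The equation becomes $\Delta u+u=0$, and \eqref{eq:smallness} applies to balls of radius at most $1$. Let $\mathcal E$ be the space of real global solutions. In polar coordinates about a point $o$, the metric is $dt^2+S(t)^2d\theta^2$, where $S(t)=\sqrt\lambda\sin(t/\sqrt\lambda)$ or $S(t)=t$. On bounded sets it converges smoothly to the Euclidean metric.

Let $\Phi(t)$ be the regular radial solution with $\Phi(0)=1$. As $\lambda\to\infty$, it converges locally uniformly to the mean of $\cos(t\theta_1)$ over $S^{n-1}$. Hence there are dimensional constants $R_0>1$ and $0<\beta<1/8$ such that, for large $\lambda$,
\begin{equation}\label{eq:Phi}
\Phi\ge\tfrac12\ \text{ on }[0,1],\qquad\Phi\le2\ \text{ on }[0,R_0],\qquad\Phi(R_0)\le-3\beta.
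\end{equation}

\begin{lemma}\label{lem:approx}
There is $b=b(n)>0$ with the following property. If $\Delta h+h=0$ and $|h|\le1$ near $\overline{B(o,4R_0)}$, then some $u\in\mathcal E$ satisfies $|h-u|\le C\exp(-\lambda^b)$ on $B(o,R_0)$.
\end{lemma}

\begin{proof}
Expand $h=\sum_mf_m(t)Y_m(\theta)$, where $Y_m$ is a spherical harmonic of degree $m$ on $S^{n-1}$ and $f_m$ is a nonzero regular solution of
\[
\mathcal L_mf:=f''+(n-1)\frac{S'}Sf'-\Bigl(\frac{m(m+n-2)}{S^2}-1\Bigr)f=0.
\]
Let $m\ge8R_0$. On $(0,4R_0]$, the last bracket is positive. Also $\mathcal L_mt^{m/2}<0$ there, because $S\le t$ and $S'/S\le1/t$. By the maximum principle, $|f_m(t)|\le(t/(4R_0))^{m/2}|f_m(4R_0)|$. Orthogonality on $B(o,2R_0)$ and interior estimates now show that, for large $k$, the sum $h^{(k)}=\sum_{m\le k}f_mY_m$ satisfies
\[
|h-h^{(k)}|\le C2^{-k/2}\qquad\text{on }B(o,R_0).
\]
On the sphere, take $k=\ell$. For $m\le\ell$, the function $f_m$ is a multiple of $\sin^m\phi\;C_{\ell-m}^{(m+(n-1)/2)}(\cos\phi)$, where $\phi=t/\sqrt\lambda$ and the last factor is a Gegenbauer polynomial. Thus $h^{(\ell)}$ extends to an element of $\mathcal E$.

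On the torus, take $k=\lfloor\lambda^{a/3}\rfloor$. Recall that
\[
\int_{S^{n-1}}e^{it\theta\cdot\xi}Y_m(\xi)\,d\xi=(2\pi)^{n/2}i^mt^{1-n/2}J_{m+n/2-1}(t)Y_m(\theta)
\]
and $J_\nu(1)\ge2^{-\nu-1}/\Gamma(\nu+1)$ for $\nu\ge0$. It follows that $h^{(k)}(x)=\int e^{ix\cdot\xi}g(\xi)\,d\xi$ with $\|g\|_1\le k^{Ck}$. By Bernstein's inequality on great circles, every polynomial $P$ of degree at most $k^2$ satisfies $\max_{S^{n-1}}|P|\le2\max_\Xi|P|$. The Hahn--Banach theorem therefore gives a measure $\mu$ on $\Xi$ with $\|\mu\|\le2\|g\|_1$ and with the same moments as $g\,d\xi$ up to degree $k^2$. The function $u=\operatorname{Re}\int e^{ix\cdot\xi}\,d\mu(\xi)$ belongs to $\mathcal E$, and on $B(o,R_0)$,
\[
|u-h^{(k)}|\le3k^{Ck}\sum_{j>k^2}R_0^j/j!\le2^{-k}.\qedhere
\]
\end{proof}

\subsection{A perforated nodal domain}

In the rescaled metric, the optimality assertion of Theorem~\ref{thm:inradius} takes the following form.

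\begin{proposition}\label{prop:perforated}
For large $\lambda$, some $u\in\mathcal E$ has a nodal domain of inner radius at most $C\omega(\log\lambda)$.
\end{proposition}

\begin{proof}
We use a large constant $A_1$ and small constants $\varepsilon$ and $c_1$, which are fixed in that order below. Put $\tau=(c_1\log\lambda)^{-1}$, and let $p$ be the largest integer with $2^p\omega(1/\tau)\le\varepsilon$. For large $\lambda$ we have $1\le p\le C\log(1/\tau)$. For $0\le k\le p$, set
\[
\tau_k=(p-k+1)^2\tau,\qquad a_k=2^{-k}\tau_k.
\]
The numbers $a_k$ decrease, and $\tau_k\le\sqrt\tau$. Consequently
\begin{equation}\label{eq:tau}
\sum_k\tau_k^{-1}\le2/\tau,\qquad\omega(1/\tau_k)\le2(p-k+1)^{n-3}\omega(1/\tau).
\end{equation}

Fix an integer $R_1\ge4R_0+2$ and use normal coordinates at $o$. Let $\mathcal G_k$ be the intersection of $[-R_1,R_1]^n$ with the union of the axis-parallel lines through $2^{-k}\mathbb Z^n$. Define
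\[
T=\bigcup_{k=0}^p\{x:d(x,\mathcal G_k)<a_k\},\qquad\mathcal K=\overline{B(o,R_0)}\setminus T.
\]
We shall find $u\in\mathcal E$ which is negative on $\partial\mathcal K$ and positive at some point of $\mathcal K$. The nodal domain of that point lies in $\mathcal K$, and so avoids $2^{-p}\mathbb Z^n$. Its inner radius is therefore at most $C2^{-p}\le C\omega(\log\lambda)$.

\smallskip
\noindent\textit{A solution with the required signs.} Let $G$ be the solution of $\mathcal L_0G=0$ given on $(0,1]$ by
\[
G(t)=\Phi(t)\int_t^1\Phi(s)^{-2}S(s)^{1-n}\,ds.
\]
By \eqref{eq:Phi} and continuous dependence for the differential equation,
\begin{equation}\label{eq:G}
ct^{2-n}-C\le G(t)\le Ct^{2-n}\qquad(0<t\le10nR_1).
\end{equation}
Since $M$ has constant curvature, $G(d(x,y))$ solves $\Delta h+h=0$ in each variable away from the diagonal. Put
\[
\nu=A_1\sum_{k=0}^p2^{-k(n-3)}\omega(1/\tau_k)^2\,\mathcal H^1|_{\mathcal G_k},\qquad V(x)=\int G(d(x,y))\,d\nu(y).
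\]
Since $\mathcal H^1(\mathcal G_k)\le C2^{k(n-1)}$, \eqref{eq:tau} gives
\[
\|\nu\|\le CA_1\sum_k4^k\omega(1/\tau_k)^2\le CA_1\varepsilon^2.
\]
If $d(x,\mathcal G_k)\le a_k$, then integration over a segment of $\mathcal G_k$ starting at a point nearest to $x$ gives
\[
\int_{\mathcal G_k}d(x,y)^{2-n}\,d\mathcal H^1(y)\ge\int_0^{2^{-k}}(a_k+t)^{2-n}\,dt\ge c\,2^{k(n-3)}\omega(1/\tau_k)^{-2}.
\]
By \eqref{eq:G}, on $\overline{B(o,R_0)}$ we have $V\ge-C\|\nu\|$ everywhere and $V\ge cA_1-C\|\nu\|$ at the points of $\overline T$. Moreover, the mean of $V$ over $B(o,1)$ is at most $C\|\nu\|$.

Choose $A_1$ with $cA_1\ge4$, and then $\varepsilon$ with $C\|\nu\|\le\beta$. There is $x_1\in B(o,1)$ with $V(x_1)\le\beta$, and necessarily $x_1\in\mathcal K$. By \eqref{eq:Phi},
\begin{equation}\label{eq:signs}
\Phi-V\le-2\beta\ \text{ on }\partial\mathcal K,\qquad(\Phi-V)(x_1)\ge2\beta.
\end{equation}

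\smallskip
\noindent\textit{Removal of the singularities.} The function $V$ is continuous on $\mathcal K$. We show that its distance in $C(\mathcal K)$ from $\mathcal E$ tends to zero. By the Hahn--Banach theorem, it suffices to bound $\int V\,d\sigma$ for signed measures $\sigma$ on $\mathcal K$ which have norm at most $1$ and annihilate $\mathcal E$. We have
\[
\int V\,d\sigma=\int\Psi\,d\nu,\qquad\Psi(y)=\int G(d(x,y))\,d\sigma(x).
\]
The function $\Psi$ solves $\Delta\Psi+\Psi=0$ in $T$, and $|\Psi(y)|\le Ca_p^{2-n}$ whenever $d(y,\mathcal G_k)\le a_k/2$ for some $k$. For $y$ in the ball $D_0=B(R_1e_1,a_0/12)$, Lemma~\ref{lem:approx} applies to a fixed multiple of $G(d(\cdot,y))$. Hence $\sup_{D_0}|\Psi|\le C\exp(-\lambda^b)$.

Every point of $\mathcal G_k$ is joined to $\mathcal G_{k-1}$ by a path in $\mathcal G_k$ of length at most $C2^{-k}$. A given $y\in\operatorname{supp}\nu$ can therefore be reached from $R_1e_1$ along consecutive paths in $\mathcal G_0,\dots,\mathcal G_p$, the $k$th of length at most $C2^{-k}$. Cover the $k$th path by successive balls of radius $a_k/12$ centered on it. This produces balls $D_0,\dots,D_K$ of nonincreasing radii, each meeting the next, with $y\in D_K$. By \eqref{eq:tau},
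\[
K\le C\sum_k\tau_k^{-1}\le Cc_1\log\lambda.
\]
Since $D_{j+1}\subset3D_j$, repeated use of \eqref{eq:smallness} with $B=3D_j$ and $E=D_j$ yields
\[
|\Psi(y)|\le Ca_p^{2-n}\exp(-\gamma^K\lambda^b).
\]
Choose $c_1$ so that $\gamma^K\ge\lambda^{-b/2}$. As $a_p^{-1}\le(\log\lambda)^C$, the right side tends to zero uniformly in $y$ and $\sigma$.

Lemma~\ref{lem:approx} also approximates $\Phi$. For large $\lambda$ there is thus $u\in\mathcal E$ with $|u-(\Phi-V)|\le\beta$ on $\mathcal K$. By \eqref{eq:signs}, it has the required signs.
\end{proof}

\end{document}
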